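\documentclass[a4paper,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmroman}{Theorem}
\renewcommand{\thethmroman}{\Roman{thmroman}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Dc}{\overline{\mathbb D}}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pt}{\partial}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\SO}{\mathrm{SO}_0(2,1)}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Fix}{Fix}

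\begin{document}

\title[Convex surfaces with prescribed data at infinity]{Convex surfaces in Minkowski space with prescribed metrics and prescribed data at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fillastre and Prosanov realized one or two flat cone-metrics on a closed surface, in a unique way, by convex polyhedra in flat (2+1)-spacetimes. We extend both theorems to metrics with no regularity and no group action. First, a CAT(0) visibility plane, with an arbitrary homeomorphism from its ideal boundary to the circle of lightlike directions, is realized by a unique convex surface in Minkowski space.

Next, we glue two Gromov hyperbolic CAT(0) planes by an arbitrary homeomorphism at infinity. They are realized by a future- and a past-convex surface, asymptotic to each other outside a polar set, if and only if no boundary arc is polar. The realization is unique. For quasi-isometric gluings the exceptional set is empty, but in general it cannot be avoided.
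\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main statements}
By the work of Alexandrov and Pogorelov, a closed convex surface in Euclidean space is completely described by its induced metric. For an unbounded convex surface this is no longer so. Olovianishnikov and Pogorelov showed that one must also prescribe how the surface approaches its asymptotic cone, see \cite{Po}. We study the corresponding problem in Minkowski space $\R^{2,1}$.

Our starting point is the cocompact polyhedral case. Let $S$ be a closed oriented surface of genus $>1$. A Fuchsian representation $\rho$ of $\pi_1S$ and a $\rho$-cocycle $\tau$ define an affine action on $\R^{2,1}$. This action is the holonomy of a future-complete and of a past-complete flat globally hyperbolic maximal spacetime, denoted by $\Omega^\pm(\rho,\tau)$.

\begin{theorem}[Fillastre--Prosanov {\cite[Theorems I$'$ and II$'$]{FP}}]\label{FP}
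Let $d,d_+,d_-$ be flat metrics on $S$ with negative singular curvatures.
\begin{enumerate}
\item For every $\rho$, some $\Omega^+(\rho,\tau)$ contains a convex polyhedral Cauchy surface marked isometric to $d$.
\item For some $(\rho,\tau)$, the spacetimes $\Omega^\pm(\rho,\tau)$ contain convex polyhedral Cauchy surfaces marked isometric to $d_\pm$.
\end{enumerate}
In both cases the spacetimes and the surfaces are unique up to marked isometry.
\end{theorem}

On the universal cover, $\rho$ amounts to an identification of the ideal boundary of $\tilde S$ with the circle $\Sp=\pt\Hy$ of lightlike directions. The marking in (2) amounts to an identification of two ideal boundaries with each other. We show that these identifications are the only data that matter.

By a \emph{convex surface} we mean the graph of a convex function $\R^2\to\R$ whose support planes are all spacelike, with its induced length metric. It is \emph{full} if its Gauss map is onto $\Hy$. A \emph{CAT(0) plane} $X$ is an oriented complete CAT(0) space homeomorphic to $\R^2$. It is a \emph{visibility plane} if any two points of the circle $\pt X$ are joined by a geodesic line, which holds whenever $X$ is Gromov hyperbolic. A \emph{realization} of $X$ is an orientation-preserving isometry $f$ from $X$ onto a full convex surface. It sends each geodesic ray to a curve with a lightlike asymptotic direction. For a visibility plane this defines an orientation-preserving homeomorphism $\pt X\to\Sp$, the \emph{boundary map} of $f$ (Lemma~\ref{bmap}).

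\begin{thmroman}\label{I}
Let $X$ be a visibility plane. Every orientation-preserving homeomorphism $\pt X\to\Sp$ is the boundary map of a realization of $X$, which is unique up to translation.
\end{thmroman}

Now let $f_\pm$ be realizations of two planes $X_\pm$, with boundary maps $\ph_\pm$. We think of them as the future-convex surface $f_+(X_+)$ and the past-convex surface $-f_-(X_-)$. Accordingly, the pairs $(gf_++\tau,\,gf_--\tau)$, with $g\in\SO$ and $\tau\in\R^{2,1}$, are called \emph{congruent} to $(f_+,f_-)$. The \emph{gluing map} of the pair is $\psi=\ph_-^{-1}\circ\ph_+$. Its \emph{support functions} are
\[s_\pm(q)=\sup_{X_\pm}\,\la f_\pm,(1,q)\ra~,\qquad q\in\R^2,\ |q|\le1~.\]
The pair is \emph{separated} if $s_++s_-\le0$, that is, if each point of the first surface is in the causal future of each point of the second. The equality $s_+(\xi)+s_-(\xi)=0$ at $\xi\in\Sp$ says that both surfaces are asymptotic to the same lightlike plane. In Theorem~\ref{FP}(2) it holds for all $\xi$, and it expresses that the two holonomies coincide.

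Suppose that $X_\pm$ are Gromov hyperbolic. Identify their boundaries by $\psi$, and let $(\cdot|\cdot)^\pm$ be the two Gromov products. A Borel subset of the boundary is \emph{polar} if it is null for every finite measure $\nu$ of \emph{finite energy}, which means that
\[\iint\big((\alpha|\beta)^++(\alpha|\beta)^-\big)\,d\nu(\alpha)\,d\nu(\beta)<\infty~.\]
A separated pair is \emph{matched} if $(s_++s_-)\circ\ph_+=0$ outside a polar set.

\begin{thmroman}\label{II}
Let $X_\pm$ be Gromov hyperbolic CAT(0) planes and let $\psi:\pt X_+\to\pt X_-$ be any orientation-preserving homeomorphism.
\begin{enumerate}
\item A matched pair with gluing map $\psi$ exists if and only if no arc is polar. If some arc is polar, there is not even a separated pair.
\item The matched pair is unique up to congruence.
\item If $\psi$ is induced by a quasi-isometry, then no arc is polar, and $s_++s_-=0$ on the whole of $\Sp$.
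\end{enumerate}
\end{thmroman}

Among pairs with $s_++s_-=0$ on $\Sp$, uniqueness holds for all visibility planes and all gluing maps (Theorem~\ref{rigid}).

Neither occurrence of polar sets can be removed, even for $X_\pm=\Hy$. There the condition in (1) asks that each arc carry a non-zero measure $\nu$ such that $\nu$ and $\psi_*\nu$ have finite logarithmic energy. It holds if $\psi$ or $\psi^{-1}$ is H\"older continuous. It fails for the log-singular homeomorphisms of C.~Bishop \cite{Bi}, which send a set of zero capacity onto the complement of a set of zero capacity.

As for the exceptional set, let $s_+(e^{i\theta})=\theta$ on $[0,2\pi)$ and $s_-(e^{i\theta})=-\theta$ on $(0,2\pi]$. Every bounded lower semicontinuous function on $\Sp$ is the boundary support function of a full convex surface of curvature $-1$ \cite{BSS1}. This surface is complete if the function is Lipschitz on one side of each point \cite[Theorem A]{BSS2}. We obtain a matched pair of hyperbolic planes with exactly one exceptional point. By (2), its gluing map is not realized by any pair with $s_++s_-=0$ on $\Sp$.

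We do not characterize the maps $\psi$ for which the exceptional set is empty, and we do not treat the existence of pairs for non-hyperbolic planes.

\begin{cor}
Let $S$ be an oriented surface of any topological type with a complete hyperbolic metric of holonomy $\rho$. Let $d,d_\pm$ be complete locally CAT(0) length metrics on $S$, quasi-isometric to it via the identity of $\tilde S$. Then $\tilde d$ has an equivariant realization with linear holonomy $\rho$, and $\tilde d_\pm$ are realized by a future- and a past-convex surface with the same holonomy. If $S$ is closed, both parts of Theorem~\ref{FP}, with uniqueness, hold for all locally CAT(0) metrics and all convex Cauchy surfaces.
\end{cor}

Indeed, deck transformations preserve the data of Theorems~\ref{I} and~\ref{II}, so the solutions are equivariant by uniqueness. Conversely, for closed $S$, convex Cauchy surfaces lift to realizations with equivariant boundary maps, and an equivariant identification of the boundaries is unique.

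\subsection{Sketch of the proof of Theorem~\ref{I} and related results}
For existence, we take a large polygon in $X$, reflect it to obtain a closed surface, apply Theorem~\ref{FP} and pass to the limit.

For uniqueness, we use the classical observation that the difference of two isometric embeddings is an infinitesimal bending of their sum, see \cite{Po}. The sum need not be convex, and its bending field has little regularity. The main tool against both difficulties is Lemma~\ref{apex}, which produces the rotation field of the bending from a causal inequality. In the coordinates of G.~Minty \cite{Mi} everything then becomes Lipschitz, and a maximum principle applies.

The smooth version of Theorem~\ref{FP}(1) is due to S.~Trapani and G.~Valli \cite{TV}. For general locally CAT(0) metrics on closed surfaces, Fuchsian realizations were constructed in \cite{FS}, without uniqueness. A common generalization of the smooth and the polyhedral results is proposed as a problem in \cite{FP}. For $X=\Hy$ and smooth surfaces, Theorem~\ref{I} amounts to the existence and uniqueness of minimal Lagrangian extensions of circle homeomorphisms. We refer to \cite{BS} for the quasisymmetric case and to \cite[Appendix A]{DMSST} for the general one.

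\subsection{Sketch of the proof of Theorem~\ref{II} and related results}
Uniqueness follows from an index count for the tangential part of the bending field, an idea going back to I.~Vekua \cite{Ve}. The closest argument is that of R.~Prosanov, J.-M.~Schlenker and G.~Smith \cite{PSS}. They prove infinitesimal rigidity for smooth cocompact surfaces in anti-de Sitter space by such a count, after arranging that the field does not vanish on the curve at infinity. Here the count is made for a finite deformation, in the spirit of the fixed point index of \cite{HS}. It is possible for arbitrary gluing maps because a circle homeomorphism meets a generic M\"obius map at finitely many points.

For existence, we compare the support function with the potential of the measure that the boundary map pulls back from $\Sp$. The comparison from below shows that the condition in (1) is necessary. The comparison from above, integrated against a measure of finite energy, gives compactness of the approximating pairs.

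The smooth version of Theorem~\ref{FP}(2) was proved in \cite{Sm}. Gluing maps at infinity were used by Bonsante--Danciger--Maloni--Schlenker \cite{BDMS} in hyperbolic and anti-de Sitter geometry, where they realized all quasisymmetric gluings of metrics of constant curvature. See \cite{Sc} for related questions.

\section{Background}

\subsection{Geodesics on convex surfaces}
We write $p=(p_0,\bar p)\in\R\times\R^2$ and $\la p,p'\ra=-p_0p_0'+\bar p\cdot\bar p'$. The open unit disc $\D$ is the Klein model of $\Hy$, and $\hat q=(1,q)$ for $q\in\Dc$. We write $p\succeq p'$ if $p-p'$ is future causal or zero. A spacelike vector $T$ defines the half-plane $H(T)=\{q\in\Dc:\la T,\hat q\ra\ge0\}$, which decreases as $T$ increases. On a convex surface all chords are spacelike, and $d(p,p')\le|\bar p-\bar p'|$.

We use standard facts on CAT(0) and Gromov hyperbolic spaces from \cite{BH}. In particular, in a CAT(0) plane every geodesic extends to a line, and a line bounds two convex half-planes. Geodesics have unit speed. We fix a base point $o$ and denote by $\gamma_\alpha$ the ray from $o$ to $\alpha\in\pt X$.

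The first part of the next lemma is a Lorentzian form of Liberman's lemma. For the second, compare \cite{FS}.

\begin{lemma}\label{liberman}
(1) Along a geodesic of a convex surface the one-sided velocities exist, are unit spacelike vectors and are non-decreasing for $\succeq$. The difference of two of them is timelike or zero.

(2) If convex surfaces converge locally uniformly to a convex surface, then the induced distances converge uniformly near each point.
\end{lemma}

\begin{proof}
The statements are local, so we may assume that all slopes are at most $k<1$. Let $z_n\to z$ be the convex functions. The length of the lift of a Lipschitz plane curve $c$ is a concave functional of $(z\circ c)'$, hence weakly upper semicontinuous. Thus $\limsup d_n\le d$.

Suppose that the approximating surfaces satisfy (1), with velocity increments in the cone spanned by the $\hat q$, $|q|\le k$. By Helly's theorem the velocities of a sequence of their geodesics subconverge almost everywhere, so the limit curve has unit speed. Hence $d_n\to d$, and the limit is a geodesic with the same property.

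Smooth convex surfaces have this property, because the acceleration of a geodesic is a non-negative multiple of the future normal. They are also CAT(0). By mollification, every surface under consideration is therefore CAT(0). Its geodesics, being unique, are limits as above. This proves (1), and then (2).
\end{proof}

So for an isometry $f$ from $X$ onto a convex surface, the functions $\la f,\hat q\ra$, $q\in\Dc$, are concave on $X$. If $x$ is a lowest point of a compact convex set $B\subset X$, meaning that it minimizes $f_0$ on $B$, then
\begin{equation}\label{dip}
\la f(y)-f(x),\hat q\ra\le d(x,y)\qquad\text{for all }y\in B,\ q\in\Dc~.
\end{equation}
Indeed, along $[x,y]$ we have $T_0\ge0$, and so $\la T,\hat q\ra\le\sqrt{1+T_0^2}-T_0\le1$.

The unit vectors of the tangent cone at a point of a convex surface form a closed curve $T(\sigma)$, the \emph{link}. We parametrize it counterclockwise by arc length. The tangent cone is intrinsically the Euclidean cone over the link, whose length $\Lambda$ is at least $2\pi$.

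\begin{lemma}\label{wedge}
The derivatives $n^\pm=T'(0\pm)$ are unit vectors orthogonal to $T(0)$, and $n^+\succeq n^-$. Let $n\perp T(0)$ be a unit vector with $n^+\succeq n\succeq n^-$. For $|\sigma|\le\Lambda/2$, let $\sigma^*$ be the point of $[-\pi,\pi]$ nearest to $\sigma$. Then
\[T(\sigma)\succeq\cos\sigma^*\,T(0)+\sin\sigma^*\,n~.\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{liberman} in the cone. The geodesic through $T(0)$ perpendicular to the generator gives the first claim. For $0<\sigma<\pi$, the initial velocity of the geodesic from $T(0)$ to $\lambda T(\sigma)$ tends to $\cos\sigma\,T(0)+\sin\sigma\,n^+$ as $\lambda\to\infty$. Its mean velocity tends to $T(\sigma)$, which gives the inequality. Negative $\sigma$ are symmetric. For $|\sigma|\ge\pi$ the two generators form a geodesic, so $T(\sigma)\succeq-T(0)$.
\end{proof}

\subsection{The boundary map}
Let $f$ be a realization of a visibility plane $X$. Its support function $s$ is convex and lower semicontinuous on $\Dc$, so its boundary values are radial limits. It is finite on $\D$. Hence $\la f,\hat q\ra\to-\infty$ at infinity, locally uniformly in $q\in\D$.

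\begin{lemma}\label{bmap}
For $\alpha\in\pt X$ there is a unique $\xi=\ph(\alpha)\in\Dc$ such that $\la f,\hat\xi\ra$ is non-decreasing along the rays ending at $\alpha$. We have $\xi\in\Sp$, and $\la T,\hat\xi\ra>0$ for all velocities $T$ of these rays. The map $\ph$ is an orientation-preserving homeomorphism.
\end{lemma}

\begin{proof}
Along a ray, the half-planes $H(T(t))$ are nested. Their intersection is convex and misses $\D$, so it is a point $\xi\in\Sp$. A continuous concave function that is non-decreasing on a ray is bounded below, hence non-decreasing, on every asymptotic ray. So $\xi$ depends only on $\alpha$. If $\la T(t),\hat\xi\ra=0$, the later increments of $T$ are orthogonal to $\hat\xi$. They then vanish by Lemma~\ref{liberman}, and the half-planes cannot shrink to a point.

The graph of $\ph$ is closed, so $\ph$ is continuous. It is injective, because $\la f,\hat\xi\ra$ cannot increase in both directions of a line. Finally, take for $o$ a lowest point of $X$. Then $\ph(\alpha)$ has positive scalar product with $\bar f(\gamma_\alpha(1))-\bar f(o)$, so $\ph$ has degree one.
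\end{proof}

We will denote by $\mu$ the pull-back by $\ph$ of the Lebesgue measure of $\Sp$.

\begin{lemma}\label{ray}
If $\gamma$ is a ray ending at $\alpha$ and $\xi=\ph(\alpha)$, then $\la f(\gamma(t)),\hat\xi\ra\to s(\xi)$.
\end{lemma}

\begin{proof}
Let $\xi=(1,0)$. We use the coordinates $a=p_0-p_1$, $b=(p_0+p_1)/2$, $z=p_2$, in which the metric is $dz^2-2\,da\,db$. The surface is the graph of a convex function $b(a,z)$ over $\{a>-s(\xi)\}$. On a support plane $db=A\,dz-B\,da$ the metric is $(dz-A\,da)^2+(2B-A^2)\,da^2$. So unit tangent vectors satisfy $|z'-Aa'|\le1$. By fullness every value of $A$ occurs. Hence $A\to\pm\infty$ as $z\to\pm\infty$, locally uniformly in $a$.

Suppose that $\lim a(\gamma(t))>l>-s(\xi)$. The convex set $\{a\le l\}\subset X$ contains a ray to $\alpha$. So the nearest point $x_t$ of this set to $\gamma(t)$ is at bounded distance from $\gamma(t)$. As $z$ is arc length on the curve $\{a=l\}$, we get $|z(x_t)|\ge t-O(1)$. On $\gamma$ we eventually have $a'\le0\le b'$, so $|z'|\le1$ and $|z(\gamma(t))|\le t+O(1)$.

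Along $[x_t,\gamma(t)]$ the function $a$ increases by a definite amount and stays bounded. Since these segments leave every compact set, $|z|$ tends to infinity uniformly on them. Integrating $|z'-Aa'|\le1$, we get $|z(\gamma(t))|-|z(x_t)|\to\infty$, a contradiction.
\end{proof}

\subsection{Approximation by closed surfaces}\label{approx}
Fix an orientation-preserving homeomorphism $\chi:\Sp\to\pt X$ and an integer $n$. Consider lines crossing radial geodesics at distance $n+1$ from $o$, at angles $\ge\pi/2$. Finitely many of them separate the ball $B(o,n)$ from the sphere of radius $n+2$. The closure of the complementary component containing $o$ is a convex polygon $P$. As rays from $o$ do not cross, there is an orientation-preserving homeomorphism $b:\pt X\to\pt P$ with $d(b(\alpha),\gamma_\alpha(n))<3$.

Take $k\ge n+5$ so large that the points $p_j=b(\chi(e^{2\pi ij/k}))$ cut $\pt P$ into arcs of length $<1$. After a small change of $b$, these points include the corners of $P$. We call the arcs the sides of $P$.

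By \cite[Chapter III]{AZ}, $P$ can be cut into arbitrarily small geodesic triangles, and the metrics obtained by replacing them with Euclidean comparison triangles converge uniformly to that of $P$. See also \cite[Section 2.4]{FS}. We endow $P$ with such a metric, within $1/n$ of the original one. Its angles are at least $2\pi$ at interior points and at least $\pi$ along the sides. Choose an even $m\ge4$ such that the angles at the $p_j$ are at least $\pi/m$.

Let $W$ be the reflection group of the regular hyperbolic $k$-gon with angles $\pi/m$ and vertices in the directions $e^{2\pi ij/k}$. Replacing each tile by a copy of $P$, we get a polyhedral CAT(0) plane $X_n$ with a cocompact $W$-action, in which $P$ is convex. Theorem~\ref{FP} applies to $X_n/\Gamma$, where $\Gamma$ is a torsion-free, orientation-preserving normal subgroup of finite index.

We identify $\pt X_n$ equivariantly with $\Sp$, and then with $\pt X$ by $\chi$. The wall through $[p_j,p_{j+1}]$ cuts off a closed arc $I_j\subset\pt X$. Non-consecutive arcs are disjoint, so $b(I_j)$ lies between $p_{j-1}$ and $p_{j+2}$. A ray of $X_n$ from a point of $P$ to $\alpha$ leaves $P$ across a wall with $\alpha\in I_j$. Hence
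\begin{equation}\label{exit}
\text{this ray leaves $P$ within distance $7$ of $\gamma_\alpha(n)$.}
\end{equation}
In particular, if $x_n\to x$ and $\alpha_n\to\alpha$, the rays of $X_n$ from $x_n$ to $\alpha_n$ converge to the ray of $X$ from $x$ to $\alpha$.

\section{Proof of Theorem~\ref{I}}

\subsection{Compactness}

\begin{lemma}\label{compact}
Let $f_n$ be polyhedral realizations of $X_n$ whose boundary maps $\ph_n$ converge uniformly to a homeomorphism $\ph$. Suppose that $f_n$ is bounded along some bounded sequence of points. Then a subsequence converges locally uniformly to a realization of $X$ with boundary map $\ph$.
\end{lemma}

\begin{proof}
We claim that over bounded sets the Gauss images stay in compact subsets of $\D$. Otherwise there are points $x_n\to x$, interior to faces, whose normals $q_n$ tend to some $\eta\in\Sp$. Draw three lines through $x_n$ at angles $\pi/3$. Their velocities define three lines of $\Hy$ through $q_n$ at angles $\pi/3$. Up to a subsequence, two of the latter shrink to $\eta$.

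By Lemma~\ref{bmap} we get two rays from $x_n$, at angle $\ge\pi/3$, whose ends both tend to $\ph^{-1}(\eta)$. They converge to the same ray of $X$. But at time $1$ they are at distance $\ge1$ from each other, which proves the claim.

So a subsequence of $f_n$ converges to a map $f$. Since $\bar f$ does not decrease distances, it is a homeomorphism onto $\R^2$. Thus $f(X)$ is a convex surface, and $f$ is an isometry by Lemma~\ref{liberman}. For $\xi=\ph(\beta)$, the function $\la f,\hat\xi\ra$ is non-decreasing along the rays to $\beta$.

It remains to prove fullness. If $\la f,\hat q\ra$ does not tend to $-\infty$ for some $q\in\D$, then it is non-decreasing along the rays to some $\alpha$. The set $H$ of all points of $\Dc$ with this property is an intersection of nested half-planes containing $q$. So it contains an open arc. Take $\xi=\ph(\beta)$ in this arc, with $\beta\ne\alpha$. A velocity $T$ of a line from $\beta$ to $\alpha$ satisfies $H\subset H(T)$, so $\la T,\hat\xi\ra>0$. This contradicts the monotonicity towards $\beta$.
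\end{proof}

Given $\ph$, take $\chi=\ph^{-1}$ in Section~\ref{approx} and apply Theorem~\ref{FP}(1) with the Fuchsian group $\Gamma$. The boundary maps of the resulting realizations are equivariant, hence equal to $\ph$. Lemma~\ref{compact} gives the existence part of Theorem~\ref{I}.

\subsection{The sum of two realizations}\label{sum}
Let $f_1,f_2$ be two realizations of a visibility plane $X$, with boundary maps $\ph_1,\ph_2$. Put
\[M=f_1+f_2~,\qquad Z=f_2-f_1~,\qquad\kappa=\ph_2\circ\ph_1^{-1}~.\]
For $q\in\D$ let $s_M(q)=\max_X\la M,\hat q\ra$, and let $m(q)$ be the compact convex set where the maximum is attained. By Lemma~\ref{liberman}, both $f_i$ are affine on the segments of $m(q)$. Hence the subdifferential of $s_M$ at $q$ is $\bar M(m(q))$.

The space $\cP=\{(x,q):x\in m(q)\}$ is proper over $\D$. On it we consider the functions
\[u=\bar M(x)~,\qquad w=Z_0(x)~,\qquad V=\pi_qZ(x)~,\qquad\text{where }\pi_qp=\bar p-p_0q~.\]
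For two points $(x,q),(x',q')\in\cP$ we denote increments by $\Delta$. We have
\begin{equation}\label{mono}
\la\Delta M,\hat q\ra\le0\le\la\Delta M,\hat q'\ra~,
\end{equation}
and the two products differ by $\Delta u\cdot\Delta q$. So $\Delta u\cdot\Delta q\ge0$, with equality exactly when $x,x'\in m(q)\cap m(q')$.

By Lemma~\ref{liberman}(2), blowing up $f_2\circ f_1^{-1}$ at a point $x$ gives an isometry of tangent cones. So the two links have a common parametrization $T_1(\sigma),T_2(\sigma)$, which matches the initial velocities of geodesics from $x$. If $x\in m(q)$, then $\la T_1+T_2,\hat q\ra\le0$.

We call $q$ \emph{active} if equality holds for some $\sigma$. This does not depend on $x\in m(q)$, as it is automatic when $m(q)$ is not a point. The inactive points form an open set, on which $m$ is single-valued and locally constant.

\begin{lemma}\label{apex}
For active $q$ there is a unique $R_q\in\SO$ fixing $\hat q$ such that
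\begin{equation}\label{causal}
R_q(f_1(y)-f_1(x))+f_2(y)-f_2(x)\succeq0\qquad\text{for all }x\in m(q),\ y\in X~.
\end{equation}
On $\Sp$, the map $R_q$ nowhere agrees with $\kappa$, and any two maps $R_q,R_{q'}$ agree somewhere.
\end{lemma}

\begin{proof}
Fix $x\in m(q)$, and let equality hold at $\sigma=0$. With the notation of Lemma~\ref{wedge},
\[\la n_1^++n_2^+,\hat q\ra\le0\le\la n_1^-+n_2^-,\hat q\ra~.\]
So we can choose $n_i$ between $n_i^-$ and $n_i^+$ with $\la n_1+n_2,\hat q\ra=0$. Both pairs $(T_i(0),n_i)$ are orthonormal and positively oriented. Let $R\in\SO$ send $(T_1(0),n_1)$ to $(-T_2(0),-n_2)$. The future vectors $R\hat q$ and $\hat q$ have the same norm and the same products with $T_2(0)$ and $n_2$, so they are equal.

By Lemma~\ref{wedge}, $RT_1+T_2\succeq0$ on the whole link. By Lemma~\ref{liberman} this is equivalent to \eqref{causal} at $x$. For $y\in m(q)$ the left-hand side of \eqref{causal} is orthogonal to $\hat q$, hence zero, so the same $R$ serves all of $m(q)$. For the same reason $RT_1(0)=-T_2(0)$ is forced, which gives uniqueness.

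Let $T_i$ be the initial velocities of the ray from $x$ to $\alpha$. If $R\ph_1(\alpha)=\ph_2(\alpha)=\xi$, then $\la RT_1+T_2,\hat\xi\ra>0$ by Lemma~\ref{bmap}. This is impossible.

Finally, if $x\in m(q)$ and $x'\in m(q')$ are distinct, then $R_q\Delta f_1\succeq-\Delta f_2\succeq R_{q'}\Delta f_1$. If $x=x'$, then $R_{q'}T_1(0)\succeq-T_2(0)=R_qT_1(0)$. In both cases $R_q^{-1}R_{q'}$ or its inverse maps a closed arc into itself, so it has a fixed point on $\Sp$.
\end{proof}

If $R_q\ne\mathrm{id}$, we denote its angle by $\theta_q\in(0,2\pi)$, and by $\tilde R_q$ its lift to $\R$ with displacement in $(0,2\pi)$.

\begin{defi}
The pair $(f_1,f_2)$ is \emph{admissible} for a lift $\tilde\kappa$ of $\kappa$ if, for all active $q$, we have $R_q\ne\mathrm{id}$ and $\tilde\kappa<\tilde R_q<\tilde\kappa+2\pi$.
\end{defi}

By Lemma~\ref{apex} this holds whenever $\tilde\kappa$ has a fixed point. For the rest of this subsection the pair is admissible.

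\begin{lemma}\label{zeta}
There is a locally Lipschitz function $\zeta$ on $\D$, equal to $-\sqrt{1-|q|^2}\cot(\theta_q/2)$ at active points, which has the sign of $\tilde\kappa-\mathrm{id}$ near every point of $\Sp\setminus\Fix\kappa$.
\end{lemma}

\begin{proof}
Write $\cot(\theta_q/2)=\sinh a$ and $\cot(\theta_{q'}/2)=\sinh a'$, and let $\ell$ be the hyperbolic distance from $q$ to $q'$. Half of the trace of a lift of $R_q^{-1}R_{q'}$ to $\mathrm{SL}_2(\R)$ is
\[\frac{\sinh a\sinh a'+\cosh\ell}{\cosh a\cosh a'}>-1~.\]
This element is not elliptic, so the expression is at least $1$. That is, $|a-a'|\le\ell$.

Suppose that $\tilde\kappa(\xi-\e)>\xi+\e$. If $q$ is near $\xi$ and $\theta_q\le\pi$, then $\tilde R_q(\xi-\e)<\xi+\e$, contrary to admissibility. So $\theta_q>\pi$ near the points where $\tilde\kappa>\mathrm{id}$. Symmetrically, $\theta_q<\pi$ near the points where $\tilde\kappa<\mathrm{id}$. It remains to glue local Lipschitz extensions with the required signs by a partition of unity.
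\end{proof}

Let $J$ be the rotation of $\R^2$ by $\pi/2$.

\begin{lemma}\label{estimates}
Over a compact convex subset of $\D$, any two points of $\cP$ satisfy
\begin{gather}
|\Delta f_i|\le C|\Delta u|~,\qquad|\la\Delta Z,\Delta M\ra|\le C|\Delta u|\,(\Delta u\cdot\Delta q)~,\label{lip}\\
\Delta V=\zeta(q'')J\Delta u-w''\Delta q+O(\Delta u\cdot\Delta q)~,\label{finite}\\
J\Delta q\cdot\Delta V=\zeta(q^*)\,\Delta q\cdot\Delta u~,\label{mean}
\end{gather}
for some $q'',q^*\in[q,q']$ and some $w''$ between $w$ and $w'$.
\end{lemma}

\begin{proof}
We may assume that $x\ne x'$. Let $q''$ be the first active point of $[q,q']$, so that $x\in m(q'')$. Put $R=R_{q''}$ and $E=R\Delta f_1+\Delta f_2$. Then $E\succeq0$, and by \eqref{mono}
\[-\la E,\hat q''\ra=-\la\Delta M,\hat q''\ra\le\Delta u\cdot\Delta q~.\]
Hence $E=O(\Delta u\cdot\Delta q)$. Moreover,
\[\Delta M=(1-R)\Delta f_1+E~,\qquad\Delta Z=-(1+R)\Delta f_1+E~.\]
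By Lemma~\ref{zeta}, $R$ stays away from the identity, so $1-R$ is uniformly bounded below on spacelike vectors. As $|\Delta M|\le2|\Delta u|$ by \eqref{mono}, the first estimate in \eqref{lip} follows. The second follows from $\la\Delta Z,\Delta M\ra=\la E,E-2R\Delta f_1\ra$.

Let $i$ be the rotation by $\pi/2$ of the plane orthogonal to $\hat q''$. On this plane $-(1+R)(1-R)^{-1}=-i\cot(\theta_{q''}/2)$. For $Y,Y'$ in it we have
\[\pi_{q''}(iY)\cdot\bar Y'=\la iY,Y'\ra=\sqrt{1-|q''|^2}\;J\bar Y\cdot\bar Y'~.\]
Thus $\pi_{q''}\Delta Z=\zeta(q'')J\Delta u+O(|E|)$. Since $\Delta V=\pi_{q''}\Delta Z-w(q''-q)-w'(q'-q'')$, we get \eqref{finite}.

For \eqref{mean}, subdivide $[q,q']$, choose points of $\cP$ over the division points, and sum the products of \eqref{finite} with $J\Delta q$. The values of $\zeta$ appear with non-negative weights of sum $\Delta q\cdot\Delta u$. The total error tends to zero with the mesh.
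\end{proof}

By \eqref{lip}, $(q,u)$ identifies $\cP$ with the graph of the subdifferential of $s_M$. So $y=q+u$ is a homeomorphism from $\cP$ onto an open subset of $\R^2$ \cite{Mi}. In this coordinate $q$ and $u$ are Lipschitz. Almost everywhere $du=Q\,dy$ and $dq=(1-Q)\,dy$, with $Q$ symmetric and $0\le Q\le1$. By Lemma~\ref{estimates}, $Z$ and $V$ are locally Lipschitz, and
\begin{equation}\label{structure}
dV=\zeta\,J\,du-w\,dq\qquad\text{almost everywhere.}
\end{equation}

\subsection{Rigidity}

\begin{lemma}\label{maxpr}
If the pair is admissible and $\tilde\kappa>\mathrm{id}$, then $\theta_q\ge\pi$ for all active $q$.
\end{lemma}

\begin{proof}
The function $\zeta^-=\min(\zeta,0)$ has compact support in $\cP$. Differentiating \eqref{structure} in the sense of distributions, we get $dw\wedge dq=d\zeta\wedge J\,du$. At almost every point choose positive orthonormal coordinates in which $Q=\mathrm{diag}(k_1,k_2)$. With subscripts on $\zeta$ and $w$ denoting derivatives, the identity reads
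\[(1-k_1)w_2=k_2\zeta_1~,\qquad(1-k_2)w_1=-k_1\zeta_2~.\]
As $\zeta$ is a Lipschitz function of $q$, we can write $\zeta_i=(1-k_i)a_i$. Then
\[\zeta_1w_2-\zeta_2w_1=a_1^2(1-k_1)k_2+a_2^2(1-k_2)k_1\ge0~.\]
By Stokes' formula $\int d\zeta^-\wedge dw=0$. So $k_2\zeta_1=k_1\zeta_2=0$ on $\{\zeta<0\}$, that is, $d\zeta^-\wedge du=0$. Applying Stokes' formula again,
\[0=\int\zeta^-(dq_1\wedge du_2+du_1\wedge dq_2)=\int\zeta^-\big((1-k_1)k_2+k_1(1-k_2)\big)\,dy~.\]
Thus $Q\in\{0,1\}$ almost everywhere on $\{\zeta<0\}$. There $u$ is a holomorphic function of $y$, so on each component either $q$ or $u$ is constant. The components are preimages of open subsets of $\D$, so it is $u$.

Hence $m$ is locally constant where $\zeta<0$. At an active point $q$ there, the affine function $q'\mapsto\la T_1(0)+T_2(0),\hat q'\ra$ has the local maximum $0$ at $q$. Then $T_1(0)=-T_2(0)$ and $R_q=\mathrm{id}$, which is excluded.
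\end{proof}

\begin{proof}[Proof of the uniqueness in Theorem~\ref{I}]
Let $\kappa=\mathrm{id}$, so the pair is admissible. Take an active point, and move it to $0$ by a Lorentz transformation.

Let $g$ be the rotation about $0$ by a small angle $-t<0$. For the pair $(gf_1,f_2)$ the point $0$ is active with angle $\theta_0+t$, and we take $\tilde\kappa=\mathrm{id}+t$. No rotation $R_q$ of this pair is the identity, since otherwise the identity would also satisfy \eqref{causal} at $0$. Each $\tilde R_q$ agrees somewhere with $\tilde R_0$, and $R_q$ nowhere agrees with $\kappa$. So the new pair is admissible, and Lemma~\ref{maxpr} gives $\theta_0+t\ge\pi$. Letting $t\to0$ and exchanging $f_1$ and $f_2$, we get $\theta_0=\pi$.

We may therefore take $\zeta=0$ for $(f_1,f_2)$. By \eqref{structure}, $dZ=\hat q\,dw$ and $dw\wedge dq=0$. Hence $\int Z\,d(h\circ q)\wedge dq_i=0$ for all $h\in C_c^\infty(\D)$. By the area formula, the almost everywhere defined function $Z\circ m$ has zero distributional gradient on $\D$. After a translation it vanishes.

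Every extreme point of a subdifferential of $s_M$ is a limit of gradients taken outside any given null set. As $Z$ is continuous, and affine on each $m(q)$, it vanishes on all the sets $m(q)$.

Finally, every $u\in\R^2$ is a subgradient of $s_M$ at a point of $\D$. Otherwise it is a subgradient of the lower semicontinuous extension at some $\xi\in\Sp$. By monotonicity, the solutions of $q_n+\e_n(u_n-u)=(1-\e_n)\xi$, with $u_n$ a subgradient at $q_n$ and $\e_n\to0$, then satisfy $|u_n-u|\le1$ and $|q_n-(1-\e_n/2)\xi|\le\e_n/2$. Here we may replace $u$ by a subgradient at $\xi$ such that $u-\xi$ is not one, and then $q_n\in\D$. The corresponding points of $X$ are bounded, since $M_0=u_n\cdot q_n-s_M(q_n)$ is bounded above. A limit point maximizes $\la M,\hat\xi\ra$, which contradicts Lemma~\ref{bmap}.

So $2\bar f_1=\bar M$ maps the union of the $m(q)$ onto $\R^2$. This union is therefore $X$, and $f_1=f_2$.
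\end{proof}

\section{Proof of Theorem~\ref{II}}

\subsection{Rigidity of pairs}
The aim of this subsection is to prove the following.

\begin{theorem}\label{rigid}
Let $X_\pm$ be visibility planes, and let $(f_i^+,f_i^-)$, $i=1,2$, be separated pairs with the same gluing map. Let $\ph_i$ and $\mu_i$ be their boundary maps and measures on $\pt X_+$. If $(s_i^++s_i^-)\circ\ph_i=0$ almost everywhere for $\mu_1+\mu_2$, for both $i$, then the pairs are congruent.
\end{theorem}

The map $\kappa=\ph_2\circ\ph_1^{-1}$ is the same for both signs. If it is a M\"obius map, we may assume that it is the identity. By Theorem~\ref{I} the realizations then differ by translations, and these are opposite because $s_i^++s_i^-=0$ almost everywhere. We now suppose that $\kappa$ is not a M\"obius map and look for a contradiction.

\subsubsection{General position}

\begin{lemma}\label{generic}
Let $f_1,f_2$ be realizations of $X$. For almost every $g\in\SO$, the map $f_2-gf_1$ is non-constant on every unbounded connected subset of $X$.
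\end{lemma}

\begin{proof}
We use $\bar f_1$ as a chart. Let $E\subset X^3$ be the set of triples, non-collinear under $f_1$, on which some $f_2-gf_1$ is constant. On $E$ the element $g$ is a locally Lipschitz function of the triple.

At almost every $(x,x',x'')\in E$, both maps are differentiable at $x$, with $df_2=A(x)\,df_1$ for some $A(x)\in\SO$. For the pair $(x,x')$, the function $\la\Delta f_2,\Delta f_2\ra-\la\Delta f_1,\Delta f_1\ra$ vanishes on $E$, and so does its derivative in $x$ almost everywhere on $E$. Then $A(x)\Delta f_1$ and $\Delta f_2$ have the same norm and the same tangential part. Both lie on the future side of the tangent plane, so they are equal. The same holds for $(x,x'')$. Thus $g=A(x)$ almost everywhere on $E$.

By Fubini's theorem, there are concentric circles with radii tending to infinity such that $g=A(x)$ almost everywhere on the intersection of $E$ with the product of any three of them. There $g$ has zero Jacobian, so its values form a null set. An unbounded connected set meets all but finitely many of the circles. The points so obtained are not collinear, since a spacelike line meets a full surface in a bounded set.
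\end{proof}

We may apply an element of $\SO$ to the first pair so that:
\begin{enumerate}
\item[(G1)] $\Fix\kappa$ is finite, and a lift $\tilde\kappa-\mathrm{id}$ changes sign at $a_1,\dots,a_{2k}$, where $k\ge2$;
\item[(G2)] $s_i^++s_i^-=0$ on $\Fix\kappa$;
\item[(G3)] $f_2^+-f_1^+$ is non-constant on every unbounded connected set.
\end{enumerate}
Indeed, $\kappa$ changes the cross-ratio of some quadruple. Perturbing the M\"obius map that agrees with $\kappa$ at three of its points, we obtain an open set of $g$ for which $\tilde\ph_2-\tilde g\tilde\ph_1$ has four alternating signs. This function is continuous, and its variation is dominated by $C(\mu_1+\mu_2)$. So almost all of its level sets are finite and avoid the two exceptional sets. Composing $g$ with a rotation adds a constant to the function. It remains to use Fubini's theorem and Lemma~\ref{generic}.

At $a\in\Fix\kappa$ the functions $s_i^\pm$ are continuous on $\Dc$, because they are lower semicontinuous and $s_i^++s_i^-\le0$ with equality at $a$. Put $\e(a)=1$ if $a$ is repelling, $\e(a)=-1$ if it is attracting, and $\e(a)=0$ otherwise.

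\subsubsection{The index count}
We apply Section~\ref{sum} to $f_i=f_i^+$. By \eqref{finite}, $V-\zeta Ju$ is a locally Lipschitz function of $q$ alone.

For $r<1$, let $\cP_r$ be the graph of the subdifferential of the restriction of $s_M$ to $\{|q|\le r\}$. It consists of the pairs $(q,\bar M(x)+tq)$ with $x\in m(q)$, $t\ge0$, and $t=0$ if $|q|<r$. The coordinate $y=q+u$ identifies it with $\R^2$. We extend $V$ to $\cP_r$ as $V(x,q)+t\zeta Jq$.

The extension is locally Lipschitz, and \eqref{mean} still holds, because the new terms have non-negative weights. So $dV-\zeta J\,du$ factors through $dq$ and is parallel to it on every tangent vector. Hence \eqref{structure} holds on $\cP_r$ with some measurable function in place of $w$. For $K\in\R^{2,1}$ put $V_K=V-\pi_qK$. Computing in an eigenbasis of $Q$, we get for any constant $c$
\begin{equation}\label{jac}
\det d(V_K+cJy)=(w-K_0)^2\det(1-Q)+\det(\zeta Q+c)~.
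\end{equation}
In particular the Jacobian of $V_K$ is non-negative. By the area formula, all its local degrees are non-negative, and at almost every value they count preimages.

Put $e(a)=s_2^+(a)-s_1^+(a)$, and let $\Pi_a$ be the plane $\{K:\la K,\hat a\ra=e(a)\}$. Outside the planes $\Pi_{a_j}$ define
\[\iota(K)=\frac12\sum_j\e(a_j)\sign\big(e(a_j)-\la K,\hat a_j\ra\big)~.\]

\begin{lemma}\label{degree}
Suppose that $K$ lies on no $\Pi_a$, $a\in\Fix\kappa$. For $r$ close to $1$, locally uniformly in $K$, the zero set of $V_K$ in $\cP_r$ is compact and has total index $1+\iota(K)$.
\end{lemma}

\begin{proof}
Let $(x,q)\in\cP$ with $q\to a\in\Fix\kappa$. Lemma~\ref{ray}, applied to both realizations along one ray, gives $\sup\la M,\hat a\ra=s_1(a)+s_2(a)$. Hence $\liminf s_M(q)\ge s_1(a)+s_2(a)$. Since $\la f_i(x),\hat q\ra\le s_i(q)\to s_i(a)$, we get $\la f_i(x),\hat q\ra\to s_i(a)$.

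Put $n=q/|q|$. From $\la f_i(x),\hat n\ra\le s_i(n)$ it follows that $(1-|q|)\,\bar f_i(x)\cdot n\le o(1)$. The same bound then holds for the height of $f_i(x)$ times $1-|q|$. By fullness the height controls $|f_i|$, so $(1-|q|)f_i(x)\to0$. Therefore
\[V\cdot n=\la Z,\hat q\ra+(1-|q|)(\bar Z\cdot n+w)\longrightarrow e(a)~.\]

Now consider a large circle in $\cP_r$. On it $|q|=r$, the parameter $t$ is large, and $n$ turns once. When $n$ is near a fixed point $a$, the component $V_K\cdot n$ does not depend on $t$ and has the sign of $e(a)-\la K,\hat a\ra$. Elsewhere $V_K\cdot Jn$ has the sign of $\zeta$, which is that of $\tilde\kappa-\mathrm{id}$. So, relative to the frame $(n,Jn)$, the field makes a half-turn of sign $\e(a_j)\sign(e(a_j)-\la K,\hat a_j\ra)$ at each $a_j$, and no other turns.
\end{proof}

Thus $\iota\ge-1$. For $f_1^-,f_2^-$ the numbers $e(a)$ change sign by (G2), so the same lemma at $-K$ gives $\iota\le1$.

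It follows that all the planes $\Pi_{a_j}$ have a common point. Indeed, any three of them meet at exactly one point. If they are not concurrent, apply the dual Sylvester--Gallai theorem to the lines cut on one plane by the others. It gives a point lying on exactly three planes, and near this point $\iota$ takes four different integer values.

After a congruence we may assume that all $e(a_j)$ vanish. Then $\cW=\{\iota=-1\}$ is an open cone. It contains the $K$ for which $\la K,\hat a_j\ra$ is positive at one repelling point and negative at the other $a_j$. It also contains those for which it is negative at one attracting point and positive at the others.

\begin{lemma}\label{avoid}
For all $(x,q)\in\cP$ we have $V(x,q)\notin\pi_q\cW$.
\end{lemma}

\begin{proof}
Otherwise $V_K$ has a zero $y_0$ for some $K\in\cW$. Moving $K$ in the direction $\hat q$, we may assume that Lemma~\ref{degree} applies. The total index is zero for $K$ and for all nearby vectors.

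Suppose that $\zeta\ne0$ at all zeros in $\cP_r$. Take a small neighbourhood of those where $\zeta$ has the sign of $\zeta(y_0)$, and a small $c$ of this sign. By \eqref{jac} the field $V_K+cJ(y-y_0)$ has positive Jacobian there, and it vanishes at $y_0$. So the index is positive, a contradiction.

Hence $\zeta(q_0)=0$ at some zero. By the proof of Lemma~\ref{degree}, $|q_0|<r$. Then $V_K$ vanishes on the whole fibre over $q_0$, so it is small over a small disc around $q_0$. Over this disc $\det(1-Q)$ has positive integral. By \eqref{jac}, so does the Jacobian of $V_{K+h\hat q_0}$ for a suitable small $h$. This field therefore has positive degree at some small value $v$. This means that the total index for $K+h\hat q_0+(0,v)$ is positive, again a contradiction.
\end{proof}

\subsubsection{The coincidence set}
Let $\Theta$ be the set of $q\in\D$ such that $V(x,q)=0$ for some $x\in m(q)$.

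\begin{lemma}\label{connected}
Some connected subset of $\Theta$ accumulates at a point of $\Fix\kappa$.
\end{lemma}

\begin{proof}
We first describe some directions in $\pi_q\cW$. For small $\eta>0$ the vector $\e(a_j)(\hat a_j-\eta\hat q)$ is in $\cW$. So $\e(a_j)(a_j-q)\in\pi_q\cW$.

Next, suppose that $q$ lies on a chord $[\xi,\xi']$ with both ends in the arc from $a_j$ to $a_{j+1}$, where $\xi$ is on the side of the repelling end. The ratio $|\eta-\xi|/|\eta-\xi'|$ is monotone as $\eta$ runs over the complementary arc. Hence $\hat\xi-\lambda\hat\xi'\in\cW$ for some $\lambda>0$, and $\xi-\xi'\in\pi_q\cW$. For $q$ in the cap cut off by $[a_j,a_{j+1}]$, these directions fill the angle between $\e(a_j)(a_j-q)$ and $\e(a_{j+1})(a_{j+1}-q)$.

So near $\Sp$ there is a continuous non-vanishing field $F(q)\in\pi_q\cW$ that equals $\e(a_j)(a_j-q)$ near $a_j$. Near any given compact subset of $\Sp\setminus\Fix\kappa$ we can take $F=-\sign(\zeta)Jq$. To find the index of $F$ we may move the $a_j$ to the vertices of a regular polygon. Then $F$ makes a negative half-turn relative to $(n,Jn)$ at each $a_j$. So its index is $1-k<0$.

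Let $\Theta'\subset\Dc\setminus\Fix\kappa$ be the set of limits of the $q$-coordinates of zeros of $V$ in $\cP_r$, as $r\to1$. It is relatively closed, and $\Theta'\cap\D=\Theta$. Suppose that no component of $\Theta'$ accumulates at a fixed point. Then each fixed point is a component of the compact set $\Theta'\cup\Fix\kappa$. So it can be cut off by a small cross-cut of $\Dc$ that avoids $\Theta'$. Let $O$ be the remaining region, and choose $F$ tangential near $\overline O\cap\Sp$.

For $r$ close to $1$, consider the part of a large disc of $\cP_r$ lying over $O$. On its boundary $V$ does not vanish. By Lemma~\ref{avoid}, $V$ is never a positive multiple of $F$ there, since the added term $t\zeta Jq$ is opposite to $F$. As $q$ has degree one over the interior, the index of $V$ is $1-k$. This is impossible, since all local degrees are non-negative.

So a component $\mathcal C$ of $\Theta'$ accumulates at a fixed point. We show that $\mathcal C\cap\D$ is connected and dense in $\mathcal C$. It is enough to see that $\Theta'$ is locally convex at the points of $\Sp$. Take a convex neighbourhood of such a point on which, say, $\zeta>0$. By \eqref{mean}, every $q\in\Theta'$ in it satisfies
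\[J(q'-q)\cdot V(x',q')\ge0\]
for all $(x',q')\in\cP$ over the neighbourhood. This condition is convex in $q$. If it holds at $q\in\D$, let $q'$ tend to $q$ from every direction. We find that the compact convex set $V(m(q),q)$ is not separated from $0$ by any line. So $q\in\Theta$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{rigid}]
Let $\mathcal C\subset\Theta$ be connected and accumulate at $a\in\Fix\kappa$. By Lemma~\ref{bmap}, $\la M,\hat a\ra$ has no maximum on $X_+$. We show that $Z$ vanishes somewhere on $m(q)$ for every $q\in\mathcal C$.

At a zero of $V$ we have $Z=w\hat q$. For two zeros close to a zero with $w\ne0$, \eqref{mono} gives $|\la\Delta Z,\Delta M\ra|\ge c\,\Delta u\cdot\Delta q$. Comparing with \eqref{lip}, we get $\Delta u\cdot\Delta q=0$, that is,
\begin{equation}\label{edge}
x,x'\in m(q)\cap m(q')~.
\end{equation}

Suppose that $q\in\mathcal C$ and $0\notin Z(m(q))$. As $q$ is not isolated in $\Theta$, there are arbitrarily close zeros $(x,q)$, $(x',q')$ with $q'\ne q$. Then $I=m(q)\cap m(q')$ is a segment containing $x$ and $x'$. On it $Z$ is affine and takes linearly independent values. Note that a set $m(q'')$ containing two points of $I$ contains $I$, and that two such sets with distinct $q''$ intersect exactly in $I$.

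Consider the $q''\in\D$ such that $I\subset m(q'')$ and $\hat q''$ is parallel to a vector of $Z(I)$. The component $N$ of $q$ in this set is a non-degenerate interval, closed in $\D$. Over a point of $N$ the field $V$ is not constant, so $\zeta\ne0$ there and the zero is unique. It has $w\ne0$. Applying \eqref{edge} to a nearby zero and to two zeros over $N$, we see that $N$ is open in $\Theta$. Hence $\mathcal C\subset N$. But then the points of $I$ maximize $\la M,\hat a\ra$, which is impossible.

So the set $\{(x,q)\in\cP:q\in\mathcal C,\ Z(x)=0\}$ projects properly onto $\mathcal C$, with convex fibres. It is therefore connected. Its projection to $X_+$ is unbounded, as otherwise a limit point would maximize $\la M,\hat a\ra$. This contradicts (G3).
\end{proof}

\subsection{Support functions and potentials}
Let $f$ be a realization of a Gromov hyperbolic plane $X$. For a measure $\nu$ on $\pt X$ put
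\[U_t\nu(\alpha)=\int\max\big((\alpha|\beta)-t,\,0\big)\,d\nu(\beta)~.\]
We compare $s$ with the potential of $\mu$, first from below.

\begin{lemma}\label{lower}
If $s$ is bounded, then $\int U_0\mu\,d\mu<\infty$.
\end{lemma}

\begin{proof}
Fix an integer $b$ much larger than the hyperbolicity constant, and let $L=20b$. For $\xi=\ph(\alpha)$, let $B_t$ be the closed ball of radius $b$ around $\gamma_\alpha(t)$, and let $h(t)=\max_{B_t}\la f,\hat\xi\ra$. This function is non-decreasing and is bounded uniformly in $\xi$. Let $r_t(\xi)$ be the supremum of the $r\le1$ such that both points $\ph^{-1}(e^{\pm ir}\xi)$ have Gromov product at least $t$ with $\alpha$. We claim that for $t$ large, independently of $\xi$,
\begin{equation}\label{incr}
h(t+L)-h(t)\ge r_{t+2L}(\xi)~.
\end{equation}

Let $\xi=(1,0)$ and take $r$ as in the definition of $r_{t+2L}$. Apply the boost fixing $\pm\xi$ and sending $e^{\pm ir}\xi$ to $(0,\pm1)$. It divides $h$ by $\tan(r/2)$. Let $x,x'$ be lowest points of $B_t,B_{t+L}$ in the new frame, and put $Y=f(x')-f(x)$.

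The rays from $x$ to the two chosen ends meet $B_{t+L}$. For large $t$, the ray from $x'$ to $\ph^{-1}(-\xi)$ meets $B_t$. By Lemma~\ref{bmap} and \eqref{dip},
\[Y_0+|Y_2|\le2b~,\qquad Y_0+Y_1\ge-2b~.\]
These inequalities imply $|\bar Y|\le Y_1-Y_0+10b$. As $|\bar Y|\ge L-2b$, we get $\la Y,\hat\xi\ra\ge8b$. By \eqref{dip} again, in the new frame $h$ increases by at least $6b$. This proves \eqref{incr}.

So $\sum_{t\in\mathbb N}r_t(\xi)$ is bounded. If $(\beta|\beta')\ge t$ with $t$ large, the rays from $o$ to the short arc between $\beta$ and $\beta'$ meet the segment $[\gamma_\beta(t),\gamma_{\beta'}(t)]$, which has bounded length. Hence the points of this arc have mutual Gromov products at least $t-C$. Parametrizing arcs of $\Sp$ by midpoint and half-length, we get
\[(\mu\times\mu)\{(\beta|\beta')\ge t\}\le4\int r_{t-C}(\xi)\,d\xi~.\]
It remains to sum over $t$.
\end{proof}

\begin{lemma}\label{slope}
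Let $x$ be a point of a line from $\alpha'$ to $\alpha$, with forward velocity $T$. Let $A$ be an arc containing $\alpha$ such that $\ph(A)$ is at distance $\ge c>0$ from $\ph(\alpha')$. Suppose that the rays from $x$ to the two endpoints of $A$ make angles $\le\pi/3$ with the ray to $\alpha'$. Then $\la T,\hat q\ra\le6\mu(A)/c$ for all $q$ in the convex hull of $\ph(A)$.
\end{lemma}

\begin{proof}
It is enough to consider $q=\eta\in\ph(A)$ with $\lambda=\la T,\hat\eta\ra>0$. The initial velocity $T'$ of the ray to $\alpha'$ satisfies $\la T',\hat\eta\ra\le-\lambda$. Apply Lemma~\ref{wedge} with $T(0)=T'$. The endpoints of $A$ are on opposite sides of the line. So their images $\xi_1,\xi_2$ satisfy
\[\xi_i\in H(Y_i)~,\qquad Y_i=\cos\sigma_i\,T'+\sin\sigma_i\,n~,\qquad-\pi/3\le\sigma_1\le0\le\sigma_2\le\pi/3~.\]
For one of the two indices, $\la Y_i,\hat\eta\ra\le-\lambda/2$.

Let $Y$ be a unit spacelike vector with $\la Y,\hat\eta\ra<0$. The inversion in the unit circle centred at $\eta$ sends the arc $H(Y)\cap\Sp$ to a segment of length $1/|\la Y,\hat\eta\ra|$. The arcs of $T'$ and $Y_i$ intersect, and they contain $\ph(\alpha')$ and $\xi_i$ respectively. Hence
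\[\frac{c}{2\mu(A)}\le\frac{|\xi_i-\ph(\alpha')|}{|\xi_i-\eta|\,|\ph(\alpha')-\eta|}\le\frac3\lambda~.\qedhere\]
\end{proof}

Let $A,A'$ be closed arcs whose images are at distance $\ge c$. Let $\alpha,\alpha'$ range over compact subsets of their interiors. Let $\gamma$ be a line from $\alpha'$ to $\alpha$ with $\gamma(0)$ nearest to $o$. For $t\ge0$ the point $\gamma(t)$ is at bounded distance from $\gamma_\alpha(t)$.

Fix a visual metric, comparable to $e^{-\e(\cdot|\cdot)}$, and a large constant $C_1$. Let $A_t$ be the closure of the component of $\alpha$ in the open ball of radius $e^{-\e(t-C_1)}$ around $\alpha$. For $t\ge t_0$ we have $A_t\subset A$. The rays from $\gamma(t)$ to the endpoints of $A_t$ stay close to the ray to $\alpha'$ for a time $C_1-O(1)$, so the angle condition of Lemma~\ref{slope} holds. Integrating the resulting bound and using Lemma~\ref{ray}, we get for $\xi=\ph(\alpha)$ and $t\ge t_0$
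\begin{equation}\label{upper}
s(\xi)\le\la f(\gamma(t)),\hat\xi\ra+C\,U_{t-C}\,\mu(\alpha)~.
\end{equation}
The constants $C$ and $t_0$ depend on $f$ only through $c$.

\subsection{Existence}
We identify $\pt X_\pm$ by $\psi$ and suppose that no arc is polar. We call a measure $\nu$ \emph{tame} if $\sup U_t^\pm\nu\to0$ as $t\to\infty$, for both signs.

If $\nu$ has finite energy and $\nu(E)>0$, then the restriction of $\nu$ to some compact $E'\subset E$ of positive measure is tame. Indeed, by Egorov's theorem we can make the convergence uniform on $E'$. If $\alpha'$ is a point of $E'$ nearest to $\alpha$, then $(\alpha|\beta)\le(\alpha'|\beta)+C$ for all $\beta\in E'$. So the convergence is uniform everywhere. In particular, every open arc supports a tame probability measure.

Apply Section~\ref{approx} to $X_\pm$ with the same $\chi$, $k$ and $m$. Theorem~\ref{FP}(2) gives realizations $f_n^\pm$ of $X_n^\pm$ with a common boundary map $\ph_n$. The function $(s_n^++s_n^-)(q)/\sqrt{1-|q|^2}$ is invariant under a cocompact group, hence bounded. So $s_n^++s_n^-$ vanishes on $\Sp$, and the pair is separated.

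\begin{lemma}\label{corner}
For each $j$ there is a point $q_j\in\D$ in the convex hull of $\ph_n(I_j)$ such that $p_j^\pm$ maximizes $\la f_n^\pm,\hat q_j\ra$, and $(s_n^++s_n^-)(q_j)\ge-3\sqrt{1-|q_j|^2}$.
\end{lemma}

\begin{proof}
By the uniqueness in Theorem~\ref{FP}(2), the holonomy extends to the reflection group. That is, $f_n^\pm\circ g=\rho(g)f_n^\pm\pm\tau(g)$ for $g\in W$. The generators act on $\Hy$ by reflections in the lines joining the ends of $\ph_n(I_j)$. These lines bound a polygon with angles $\pi/m$, whose vertices we call $q_j$. Its sides have length $\ell\ge1$, because non-consecutive lines do not meet.

The Gauss image of $p_j^\pm$ is convex and invariant under the stabilizer of $q_j$, so it contains $q_j$. Let $v(t)$, $0\le t\le\ell$, parametrize the side $[q_j,q_{j+1}]$ in the hyperboloid. The vector $f_n^+(p_j^+)+f_n^-(p_j^-)$ is fixed by the stabilizer, so it equals $\lambda v(0)$. Likewise, the corresponding vector at $p_{j+1}$ is $\lambda'v(\ell)$.

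Along the side $[p_j^\pm,p_{j+1}^\pm]$ the velocities $T$ lie in the plane of the $v(t)$, and $\la T,v(0)\ra\le0\le\la T,v(\ell)\ra$. So they are of the form $v'(t)$ with $0\le t\le\ell$. The two sides have total length at most $2$. Taking the product of $\lambda'v(\ell)-\lambda v(0)$ with $v'(\ell)$, we get $\lambda\sinh\ell\le2\cosh\ell$. Thus $\lambda\le3$.
\end{proof}

Fix disjoint closed arcs $A,A'$, tame probability measures $\nu,\nu'$ supported in their interiors, and $c>0$. A Lorentz frame is \emph{good} for $n$ if $\ph_n(A)$ and $\ph_n(A')$ are at distance $\ge c$ in it. The constants below depend neither on $n$, assumed large, nor on the good frame.

Take $\alpha\in I_j$ and $\alpha'\in I_{j'}$ in the supports of $\nu$ and $\nu'$. Let $\gamma^\pm$ be the geodesic of $X_n^\pm$ from $p_{j'}^\pm$ to $p_j^\pm$, with $\gamma^\pm(0)$ nearest to $o$. Using the half-turns about its endpoints, we extend it to a line with ends in $I_{j'}$ and $I_j$.

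We repeat the proof of \eqref{upper} on the segment up to $p_j^\pm$, with the arcs $A_t$ of $X_\pm$. If $C_1$ is large, these contain $I_j$. By \eqref{exit}, the angle condition only involves geodesics of the polygon $P^\pm$, whose metric is within $1/n$ of that of $X_\pm$. So the constants are uniform, and for $t\ge t_0$ on this segment
\begin{equation}\label{uppern}
s_n^\pm(q_j)=\la f_n^\pm(p_j^\pm),\hat q_j\ra\le\la f_n^\pm(\gamma^\pm(t)),\hat q_j\ra+C\,U_{t-C}^\pm\,\mu_n(\alpha)~.
\end{equation}
A symmetric inequality holds for $q_{j'}$. By Fubini's theorem,
\begin{equation}\label{fubini}
\int U_t^\pm\mu_n\,d\nu=\int U_t^\pm\nu\,d\mu_n\le2\pi\sup U_t^\pm\nu~.
\end{equation}

\begin{lemma}\label{bounded}
Take a sequence of good frames. After opposite translations, $|s_n^\pm|\le C$ on $\Dc$, and $|f_n^\pm(x_n^\pm)|\le C$ for some bounded sequences $x_n^\pm$. The maps $\ph_n$ are equicontinuous.
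\end{lemma}

\begin{proof}
By \eqref{fubini} we can choose $\alpha,\alpha'$ so that all the potentials in \eqref{uppern} are bounded. Let $x_n^\pm$ be a lowest point of $\gamma^\pm([-t_0,t_0])$. By \eqref{dip},
\[s_n^\pm(q)\le\la f_n^\pm(x_n^\pm),\hat q\ra+C\qquad\text{for }q=q_j,\ q_{j'}~.\]
Translate so that $f_n^+(x_n^+)=0$. Then $Y=f_n^-(x_n^-)\succeq0$. By Lemma~\ref{corner}, $\la Y,\hat q\ra\ge-C$ at $q_j$ and $q_{j'}$, hence at their midpoint. The midpoint stays in a compact subset of $\D$, so $Y$ is bounded. The bound on $s_n^\pm$ follows from $0\le s_n^+(q)\le-s_n^-(q)\le-\la Y,\hat q\ra$.

Suppose that $\beta_n,\beta_n'$ have the same limit, while their images $\xi_n,\xi_n'$ stay apart. For fixed $t$ and large $n$, the rays from $x_n^+$ to these ends are at distance $\le1$ at time $t$. Let $p$ be the image of a lowest point of the segment joining them. By \eqref{dip}, $\la p,\hat\xi_n\ra$ and $\la p,\hat\xi_n'\ra$ are at least $-1$. So $p_0\le\lambda|\bar p|+1$ with a fixed $\lambda<1$. The bound on $s_n^+$ gives $|\bar p|\le p_0+C$. Thus $|\bar p|$ is bounded independently of $t$. But $|\bar p|\ge t-1$, a contradiction.
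\end{proof}

\begin{lemma}\label{exist}
Up to congruences, a subsequence of $(f_n^+,f_n^-)$ converges to a matched pair with gluing map $\psi$.
\end{lemma}

\begin{proof}
We claim that the cross-ratio of the images of four fixed distinct points does not degenerate. Otherwise there are disjoint arcs $A,A'$ whose images shrink, in suitable frames, to two antipodal points. Divide $\Sp$ into four quarters, two of them centred at these points. Boosting along their axis, we get an unbounded number of good frames in which the preimages of a third quarter are pairwise disjoint. One of these preimages has diameter tending to zero, contrary to Lemma~\ref{bounded}.

Normalize $\ph_n$ at three points. By the claim, these frames are good for any $A,A'$ with a suitable $c$. So a subsequence of $\ph_n$ converges uniformly to a homeomorphism $\ph$. By Lemmas~\ref{bounded} and~\ref{compact}, the $f_n^\pm$ subconverge to realizations $f_\pm$ with boundary map $\ph$. The limit pair is separated.

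Let $\nu$ be a tame probability measure supported in the interior of an arc $A$. Fix $t$ and add the two inequalities \eqref{uppern}. As $n\to\infty$, the points $\gamma^\pm(t)$ stay bounded and $q_j\to\ph(\alpha)$, uniformly in $\alpha$. By Lemma~\ref{corner},
\[-o(1)\le(s_++s_-)(\ph(\alpha))+C\,(U^+_{t-C}+U^-_{t-C})\mu_n(\alpha)~.\]
Integrate against $\nu$, use \eqref{fubini}, and let first $n$ and then $t$ tend to infinity. We get $\int(s_++s_-)\circ\ph\,d\nu\ge0$. Hence the set where $(s_++s_-)\circ\ph<0$ supports no tame measure, and so it is polar.
\end{proof}

\subsection{Proof of Theorem~\ref{II}}
The support functions of a separated pair are bounded, since each is bounded below and their sum is non-positive. By Lemma~\ref{lower} the measure $\mu$ has finite energy. It charges every arc, so no arc is polar. Together with Lemma~\ref{exist}, this proves (1).

For two matched pairs, both exceptional sets are polar, hence null for $\mu_1$ and $\mu_2$. So Theorem~\ref{rigid} gives (2).

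Let $\psi$ be induced by a quasi-isometry $\Phi$. An arc of visual diameter $\ell$ in $\pt X_+$ carries a probability measure giving mass at most $4r/\ell$ to every ball of radius $r$. To see this, lift the normalized Lebesgue measure of $[0,\ell/2]$ by a measurable section of the distance function to a point of the arc. Such a measure has finite energy, because $(\cdot|\cdot)^-\le C(\cdot|\cdot)^++C$. So no arc is polar.

Now fix $\alpha$ and a large $t$. Put $x_+=\gamma_\alpha(t)$, $x_-=\Phi(x_+)$ and $t_\pm=d(o,x_\pm)$. On each side of $\alpha$ take an adjacent arc of visual diameter $e^{-\e t}$, with its measure $\nu$. The functions $U^\pm_{t_\pm-C}\,\nu$ are bounded independently of $t$. For the sign $-$ this holds because $\Phi$ changes differences of Gromov products by a bounded factor, up to an additive constant. The supports of these functions shrink to $\alpha$, so $\int U^\pm_{t_\pm-C}\,\mu\,d\nu\to0$.

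By \eqref{upper} we find points $\eta_1,\eta_2$ on the two sides of $\xi=\ph(\alpha)$, tending to $\xi$, such that
\[(s_++s_-)(\eta_i)=0~,\qquad s_\pm(\eta_i)\le\max_{B(x_\pm,C)}\la f_\pm,\hat\eta_i\ra+o(1)~.\]
Let $v$ be the unit vector parallel to $\hat\eta_1+\hat\eta_2$, so that $|\la v,\hat\eta_i\ra|=|\eta_1-\eta_2|/2\to0$. By \eqref{dip} in the frame of $v$, a single point of $B(x_\pm,C)$ attains both maxima up to $o(1)$. Hence $s_++s_-\ge-o(1)$ on the chord $[\eta_1,\eta_2]$. These chords cross the radius ending at $\xi$ at points tending to $\xi$. So $(s_++s_-)(\xi)=0$, which proves (3). \qed

\end{document}
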